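\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{An $h$--principle for wrinkled fibrations with a cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lekili decomposed deformations of wrinkled fibrations on a closed $4$--manifold into isotopies and four moves, and Williams and Gay--Kirby showed that these connect any two homotopic fibrations. We show that, once there is a cusp, the moves are needed only to correct homotopy-theoretic data. Wrinkled fibrations with at least one cusp satisfy the parametric $h$--principle. In particular, two of them are isotopic, with no move and no stabilization, as soon as they are formally isotopic. This fails without a cusp, even for fibrations of $S^4$ with a single fold circle, but it holds for a class of broken fibrations which we call \emph{loose}. For arbitrary homotopic fibrations, the least number of moves between them exceeds its formal counterpart by at most $2$, and this constant is optimal.
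\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wrinkled fibrations}
Let $X$ be a closed, connected, oriented $4$--manifold and $\Sigma$ a closed, connected, oriented surface. Following Lekili \cite{L}, a smooth map $f\colon X\to\Sigma$ is a \emph{wrinkled fibration} if each of its singular points has one of the models
\[
(t,\;x^2+y^2-z^2),\qquad (t,\;x^3-3xt+y^2-z^2),\qquad w_1^2+w_2^2 ,
\]
the last one in oriented complex charts. We call these points \emph{folds}, \emph{cusps} and \emph{Lefschetz singularities}, so that folds and cusps are indefinite unless we say otherwise. A \emph{broken fibration} is a wrinkled fibration without cusps. In a \emph{family} of wrinkled fibrations we require that the charts can be chosen, locally, to depend smoothly on the parameter. An \emph{isotopy} is a family over $[0,1]$. As in \cite{L}, critical values may cross one another during an isotopy.

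The main theorem of \cite{L} reduces a generic path of such maps to isotopies and four moves: birth, merging, flipping and wrinkling. We count their inverses as moves too, and call a finite sequence of isotopies and moves a \emph{deformation}. Each move changes the number of cusps. In the last section of his paper, Lekili conjectured that homotopic fibrations are always related by a deformation, and asked for an $h$--principle for wrinkled fibrations. The conjecture was proved by Williams \cite{W}, and by Gay and Kirby \cite{GK} over any base and with control on the connectedness of the fibres. These theorems do not say which moves are needed, how many, or when isotopy alone is enough.

\subsection{Formal fibrations}
Isotopy preserves more than the homotopy class of $f$. It also preserves the differential, as a surjective bundle map away from the singular set.

\begin{definition}
A formal wrinkled fibration is a smooth map $f\colon X\to\Sigma$ together with a bundle map $F\colon TX\to f^*T\Sigma$ such that, near each point where $F$ is not surjective, $F=df$ and $f$ has one of the three models above. It is genuine if $F=df$ everywhere.
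\end{definition}

Formal families, formal isotopies and formal deformations are defined in the same way. Near the points where $F$ is not surjective they are genuine families, isotopies or deformations, and elsewhere $F$ is unrelated to $df$. We say that $f$ has \emph{finite index} if $f_*\pi_1(X)$ has finite index in $\pi_1(\Sigma)$. A genuine fibration has finite index, because its lift to the corresponding covering of $\Sigma$ is an open map with compact image. Our main result is the following.

\begin{theorem}\label{main}
Let $P$ be a closed ball of any dimension $k\ge0$. Consider a family over $P$ of formal wrinkled fibrations of finite index, with at least one cusp, which is genuine near $\del P$. Then it is homotopic rel $\del P$, through formal families, to a genuine family. In particular, two wrinkled fibrations with cusps are isotopic if and only if they are formally isotopic.
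\end{theorem}

One would like to assume only that there is a fold, so as to include broken fibrations. That statement is false, but it can be repaired. We call a fibration \emph{loose} if it contains a \emph{zigzag}, which is a cancelling pair of fold arcs as at the start of a merging move (Definition~\ref{zigzag}). Every fibration with a cusp is loose.

\begin{theorem}\label{loose}
\
\begin{enumerate}
\item[a)] Every formal wrinkled fibration of finite index with at least one fold point is formally isotopic to a loose wrinkled fibration, and the latter is unique up to isotopy.
\item[b)] There are two broken fibrations $S^4\to S^2$, each with one fold circle and no Lefschetz singularity, which are formally isotopic but not isotopic.
\end{enumerate}
\end{theorem}

The fold is needed in a), since $T^4$ is parallelizable but does not fibre over $S^2$.

We now return to the moves. For homotopic wrinkled fibrations $f_0$ and $f_1$, let $d(f_0,f_1)$ be the least number of moves in a deformation from one to the other. It is finite by \cite{W,GK}. Let $d_{\rm for}(f_0,f_1)$ be the least number of moves in a formal deformation.

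\begin{theorem}\label{moves}
\
\begin{enumerate}
\item[a)] Suppose two loose wrinkled fibrations are joined by a formal deformation which has a fold point at every moment. Then they are joined by a genuine deformation with exactly the same sequence of moves.
\item[b)] Any formal deformation between two wrinkled fibrations can be replaced by a genuine one, at the cost of one birth at the beginning and one inverse birth at the end. Hence
\[
d_{\rm for}(f_0,f_1)\le d(f_0,f_1)\le d_{\rm for}(f_0,f_1)+2 .
\]
The constant $2$ cannot be lowered.
\end{enumerate}
\end{theorem}

\subsection{Wrinkles and zigzags}
The $h$--principle for maps with prescribed singularities goes back to Eliashberg \cite{E1,E2}. When the fibres have positive dimension, his theorem requires folds of all indices, including the definite ones, which are forbidden here. Saeki \cite{S} showed how to remove definite folds, without keeping the rest of the singular set. Baykur and Saeki \cite{BS} realized every non-empty null-homologous oriented link as the fold locus of a broken fibration. That is the closest predecessor of the existence statement in Theorem~\ref{loose}.

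Our model for the uniqueness statements is the theorem of Eliashberg and Mishachev \cite{EM2} on fold maps between manifolds of the same dimension. We take from it the idea of chopping wrinkles into small pieces and absorbing them into a zigzag, as well as the division of fold maps into a flexible and a rigid class. The word ``loose'' is borrowed from Murphy \cite{M}.

The proof starts with the wrinkling theorem \cite{EM1}, which makes a formal family genuine at the price of extra singular circles of two kinds, definite and indefinite. Our zigzags can absorb only the second kind. The main work is therefore to trade a definite wrinkle for an indefinite one, with parameters and without changing the formal class. This is a version of Smale's handle trading, which also underlies \cite{GK}. It needs a nearby local section whose image contains that of the wrinkle, and the finite index hypothesis is used to supply such sections.

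Section~\ref{s2} sets up the local models, and Section~\ref{s3} describes three deformations: chopping, trading and absorbing. The local sections are constructed in Section~\ref{s4}. We prove Theorem~\ref{main} in Section~\ref{s5}, and Theorems~\ref{loose} and~\ref{moves} in Section~\ref{s6}. Apart from standard differential topology, Theorem~\ref{main} relies only on the wrinkling theorem and on one-dimensional convex integration.

\section{A local modification of formal fibrations}\label{s2}

Fix a closed ball $P\subset\R^k$. A \emph{patch} is a closed $k$--ball smoothly embedded in the interior of $P$, or the intersection of $P$ with a small round ball centred on $\del P$. Interiors of patches are taken in $P$. The charts, arcs and surfaces below come in smooth families over patches. We regard them as subsets of $P\times X$, and they are always defined on slightly larger sets than the compact sets we name.

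A compact set $K\subset P\times X$ is \emph{thin} if each slice $K_p\subset X$ lies in a finite union of smooth images of compact surfaces. Thus paths and graphs can be pushed off $K_p$.

A \emph{formal map} is a smooth family $(f_p,F_p)$, $p\in P$, of maps $X\to\Sigma$ and bundle maps $TX\to f_p^*T\Sigma$, such that the set $Z$ where $F$ is not surjective is thin and $F=df$ near $Z$. Formal families and formal deformations are both examples. A homotopy of formal maps is \emph{admissible} if it is constant for $p$ near $\del P$ and if, near each point of its singular set, it is either constant or a genuine family of folds. By compactness, such a homotopy is constant near all cusps, Lefschetz singularities and moves.

An arc or surface in $X$ is \emph{transverse} if $f$ is a submersion near it and restricts to an immersion on it. We use three standard facts, all valid in families over a patch.
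\begin{itemize}
\item A transverse arc can be thickened to a transverse ribbon, prescribed near its ends. One integrates a lift of a vector field normal to its image.
\item \emph{Fibre coordinates} along a transverse surface are functions $y,z$ vanishing on it such that $(f,y,z)$ is a local diffeomorphism. They extend from part of the surface to all of it whenever the induced trivialization of $\ker df$ does.
\item Finitely many disjoint families of embedded $4$--balls can be made independent of $p$ by composing with a family of diffeomorphisms of $X$.
\end{itemize}

A \emph{suspension chart} over a patch $B$ is a family of embeddings in $X$ of
\[
\{(t,x,y,z):\ (t,x)\in\Delta,\ |y|\le\rho_1,\ |z|\le\rho_2\},
\]
where $\Delta$ is a round disc or a rectangle, in which
\[
f_p=\varphi_p(t,u),\qquad u=h(p,t,x)+y^2\pm z^2 .
\]
Here $\varphi_p$ is an immersion of an open subset of $\R^2$ into $\Sigma$. The chart is \emph{definite} or \emph{indefinite} according as the sign is $+$ or $-$. Its \emph{core} is $\{y=z=0\}$ and its \emph{radii} are $\rho_1,\rho_2$. Our basic modification changes the function $h$.

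\begin{lemma}\label{modify}
Let $m_-<0<m_+<\rho_1^2$. Assume $m_->-\rho_2^2$ in the indefinite case. In the definite case assume $m_+<\rho_2^2$, and allow $m_-=-\infty$. There is a function $\beta(y,z)$, equal to $1$ near the origin and to $0$ near the boundary, such that for every $\mu(p,t,x)$ with values between $m_-$ and $m_+$ the function $\tilde u=u+\beta\mu$ satisfies
\begin{equation}\label{signs}
y\,\del_y\tilde u>0\ \text{ for } y\ne0,\qquad \pm z\,\del_z\tilde u>0\ \text{ for } z\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
Put $\beta=\zeta_1(y^2)\zeta_2(z^2)$, where $\zeta_i$ is non-increasing, equal to $1$ near $0$ and to $0$ near $\rho_i^2$. Then
\[
\del_y\tilde u=2y(1+\mu\zeta_1'\zeta_2),\qquad \del_z\tilde u=2z(\pm1+\mu\zeta_1\zeta_2').
\]
It suffices to take $\max|\zeta_i'|$ close enough to $\rho_i^{-2}$.
\end{proof}

By \eqref{signs}, the map $\varphi_p(t,\tilde u)$ is singular exactly at the points of the core where $(h+\mu)_x=0$. In the indefinite case, simple zeros give folds. Also by \eqref{signs}, $\tilde u$ lies between values which it takes on the boundary of the $(y,z)$--rectangle or, in the definite case, on the core. So $\varphi_p(t,\tilde u)$ is always defined in the indefinite case. In the definite case it is defined if the segments from $(t,h)$ to $(t,h+\mu)$ lie in the domain of $\varphi_p$. The next lemma will provide the functions $\mu$.

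\begin{lemma}\label{onevar}
Let $A$ be a compact manifold with corners and $J$ a compact interval. Let $h,\eta$ be smooth functions on $A\times J$, with $h_x$ and $\eta$ positive on $A\times\del J$, and fix bounds $m_-<0<m_+$. Call $\tilde h\colon J\to\R$ a solution at $a\in A$ if
\[
\tilde h=h(a,\cdot)\ \text{near }\del J,\qquad m_-<\tilde h-h(a,\cdot)<m_+,\qquad \tilde h_x=c\,\eta(a,\cdot)
\]
for some smooth positive function $c$. If there is a solution at every $a$, then there is a smooth family of solutions, equal to $h$ near $A\times\del J$. It can be taken to extend such a family given near a closed subset of $A$.
\end{lemma}

\begin{proof}
The solutions at $a$ form a convex set. By a partition of unity, it is enough to extend a solution at $a_0$, with multiplier $c_0$, to nearby $a$. Change $c_0$ slightly near $\del J$ so that it equals $(h_x/\eta)(a,\cdot)$ there. Then add a small multiple of a bump function, supported in the interior where $\eta>0$, so that $\int_Jc\,\eta=\int_Jh_x$. Now integrate.
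\end{proof}

\begin{definition}\label{zigzag}
A zigzag is an indefinite suspension chart with $\Delta=I\times[x_0,x_1]$, on which $F=df$, such that for each $(p,t)$ the function $h_x$ is positive at $x_0$ and $x_1$ and has exactly two zeros, both simple, and
\[
h(p,t,x_0)<h(p,t,x)<h(p,t,x_0)+\rho_2^2\qquad\text{for } x_0<x\le x_1 .
\]
A wrinkled fibration is loose if it has a zigzag.
\end{definition}

Choose an interior point $t_*\in I$. The \emph{spine} of the zigzag is the rectangle $\{t=t_*,\,y=0\}$, and its \emph{base point} is $(t_*,x_1,0,0)$. The spine is thin. Since the definition puts no condition on $I$ or $\rho_1$, every neighborhood of the spine contains a zigzag. Varying $t_*$ gives disjoint \emph{parallel} spines.

There are zigzags arbitrarily near a cusp, and not containing it. Indeed, in the model $h=x^3-3xt$, take $t$ close to $\epsilon^2$, $|x|\le3\epsilon$ and $\rho_1=\rho_2=\epsilon<1/36$.

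A \emph{tube} is a suspension chart, over a patch in the interior of $P$, with $h_x>0$ on $\del(B\times\Delta)$. A formal map is \emph{tubular} if it comes with finitely many disjoint tubes missing $Z$, such that $F=df$ outside them and
\begin{equation}\label{reg}
F=d\varphi_p\circ(dt,\;du+\nu\,dx)
\end{equation}
in each of them. Here $\nu(p,t,x,y,z)$ has compact support in the interior of the tube, and $h_x+\nu>0$ on the core.

The functions $\nu$ with these properties form a convex set, and each of them makes \eqref{reg} surjective. Hence, up to admissible homotopy, we may shrink the radii of a tube, replace it by disjoint smaller tubes whose interiors contain the set $\{h_x\le0\}$ of the core, and discard a tube with $h_x>0$ everywhere. We may also apply Lemma~\ref{modify} with a compactly supported $\mu$. For this we use $u+s\beta\mu$ and $\nu-s\beta\mu_x$, $s\in[0,1]$, and then shrink the tube into $\{\beta=1\}$.

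\begin{theorem}[Eliashberg--Mishachev \cite{EM1}]\label{EM}
Let $(f,F)$ be a formal map and let $K\supset Z\cup(\del P\times X)$ be a closed set near which $F=df$. Then $(f,F)$ is admissibly homotopic, rel a neighborhood of $K$, to a tubular formal map whose tubes miss $K$ and whose underlying map is arbitrarily $C^0$--close to $f$.
\end{theorem}

This is the fibered wrinkling theorem, applied on the complement of $Z$; see also \cite[4.4.2]{EM2} and \cite[Section 6.1]{EGM}. That theorem produces disjoint wrinkles. Each is a neighborhood of $\{|p|^2+t^2+x^2\le1,\ y=z=0\}$ on which the map is
\[
(t,\;x^3+3(|p|^2+t^2-1)x\pm y^2\pm z^2),
\]
and its regularized differential is \eqref{reg}. To obtain a tube, restrict to $|p|\le1+\epsilon$ and $|p|^2+t^2+x^2\le(1+2\epsilon)^2$, rescale $(t,x)$ by a function of $p$, and change the signs of $x$ and $u$ if necessary.

\section{A set of deformations of tubular maps}\label{s3}

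In this section $(f,F)$ is a tubular formal map.

\runin{Deformation 1 (Chopping):}
A tube is \emph{shallow} if $\Delta$ is a rectangle, both radii are equal to some $r$, and $\max h-\min h<r^2$.

\begin{lemma}\label{chop}
Given a tube and $\epsilon>0$, an admissible homotopy supported in the tube, and moving $f$ by less than $\epsilon$, replaces it by finitely many shallow tubes. These are restrictions of the same embedding over boxes $B_j\times I_j\times J_j\subset B\times\Delta$ of diameter less than $\epsilon$, and the intervals $J_j$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Fix $\beta$ as in Lemma~\ref{modify}, equal to $1$ on $[-r,r]^2$, and fix $M>\max|h_x|$. Choose finitely many small boxes $B^i\times I^i\times J^i$ in the interior of $B\times\Delta$, functions $\chi_i(p,t)\ge0$ supported in the interior of $B^i\times I^i$, and compact intervals $\hat J^i\subset\operatorname{int}J^i$, so that the sets $\{\chi_i=1\}\times\hat J^i$ cover $\{h_x\le0\}$.

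Let $\lambda_i(x)$ be a $C^0$--small sawtooth function supported in $J^i$. Outside the interiors of finitely many short exceptional intervals in $J^i$, we require $\lambda_i'\ge0$ everywhere and $\lambda_i'=M$ on $\hat J^i$. The exceptional intervals for all $i$ can be taken disjoint. Apply Lemma~\ref{modify} with $\mu=\sum\chi_i\lambda_i$. Then $(h+\mu)_x>0$ outside the interiors of the boxes $B^i\times I^i\times J$, where $J$ is exceptional for $\lambda_i$. These boxes, with radii $r$, give the new tubes. They are shallow when the boxes and $\mu$ are small enough.
\end{proof}

\runin{Deformation 2 (Trading):}
Fix a metric on $\Sigma$. By a \emph{convex disc} we mean an open metric disc of radius less than the convexity radius. A \emph{sheet} over a patch $B$ and a convex disc $V$ is a family of sections $D_p\colon\overline V\to X$ of $f_p$, $p\in B$, near which $F=df$. Its \emph{base point} is the image of the centre of $V$. A sheet has a product neighborhood $\overline V\times[-1,1]^2$ on which $f_p$ is the projection, and hence it has disjoint \emph{parallel} copies.

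\begin{lemma}\label{trade}
Let $T$ be a definite tube over $B$ with rectangular core, and let $D$ be a sheet over $B$ and $V$ which misses all the tubes. Suppose $T$ and a product neighborhood of $D$ are independent of $p$. Let $U\subset X$ be a connected open set containing $T$ and the base point of $D$. Suppose that for $p\in B$ it meets neither $Z$ nor another tube, and that $f_p(U)\subset V$. Let $N$ be any neighborhood of $D$. Then an admissible homotopy supported in $B\times(U\cup N)$ replaces $T$ by an indefinite tube over $B$.
\end{lemma}

\begin{proof}
In a definite chart we may lower $h$ as much as we like. So we can remove the singularities of $T$ once we have prolonged its core downwards to a level below the minimum of $h$. There is room for this near $D$, and the new indefinite tube will lead the core there.

Write $\Delta=I\times[x_0,x_1]$ with $I=[t_0,t_1]$. Changing $\varphi_p$, we may assume that $t_0>0$ and that $h=0$ on the bottom edge $\{x=x_0\}$. Fix $\rho$ slightly larger than $\sqrt{t_1}$. Choose a smooth function $m(p,t)<\min_xh(p,t,x)$, so close to this minimum that $\varphi_p$ is defined, with values in $V$, on $\{t\in I,\ m\le u\le0\}$. Choose a patch $B'\subset\operatorname{int}B$ such that $h_x>0$ for $p\notin\operatorname{int}B'$.

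\smallskip
\emph{Step 1: a surface joining $T$ to $D$.}
Identify $V$ with a disc in $\R^2$ centred at $0$, and write $(q,w)$ for points of $\overline V\times[-1,1]^2$. Choose an embedded arc $\delta\colon[0,\rho]\to U$ with
\[
\delta(\sigma)=\big((\sigma^2,0),(\sigma,0)\big)\quad\text{for small }\sigma ,
\]
and such that $\delta(\sigma)$ is the point $(\sigma^2,x_0,0,0)$ of the bottom edge for $\sigma^2$ near $[t_0,\rho^2]$. Apart from these parts it should miss $D$ and the core of $T$. For small $r$, the set $H=\overline V\times[-r,0]\times[-r,r]$ lies in $N$, misses the tubes, and meets $\delta$ only at $\delta(0)$.

By Lemma~\ref{arcs}, a $C^0$--small perturbation of the middle of $\delta$, depending on $p$, makes it transverse for $\sigma>0$. Then $t\mapsto f_p\delta(\sqrt t)$ is an immersed curve in $V$, smooth up to $t=0$. So $\varphi_p$ extends to an immersion into $V$ of a neighborhood of $[0,\rho^2]\times\{0\}$, with $f_p\delta(\sigma)=\varphi_p(\sigma^2,0)$.

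We define a surface $S(\sigma,u)$ satisfying
\[
f_p\,S(\sigma,u)=\varphi_p(\sigma^2,u).
\]
Its domain is a small neighborhood of the union of $[-\rho,\rho]\times\{0\}$ and $\{\sigma<0,\ \sigma^2\in I,\ m\le u\le0\}$. Let $\psi\colon\R\to(-r,r)$ be a diffeomorphism equal to the identity near $0$. For $\sigma\le0$, and for small positive $\sigma$, put
\[
S(\sigma,u)=\big(\varphi_p(\sigma^2,u),\,(\psi(\sigma),\psi(u))\big).
\]
Along the bottom edge, let $S$ be the core of $T$ parametrized by $(\sqrt t,u)$. In between, let it be a transverse ribbon along $\delta$. The part $\sigma\le0$ is embedded in $H$, because its second coordinate is an embedding. Hence, after shrinking the domain, the union of $S$ and the core of $T$ is an embedded surface.

\smallskip
\emph{Step 2: the new tube.}
Near the arc $S([-\rho,\rho]\times\{0\})$ we can write $f_p=\varphi_p(t,u)$, which defines functions $t$ and $u$ there. We complete them to coordinates $(t,u,a,b)$ with $a=\sigma$ and $b=0$ on $S$. Near $\sigma=0$, take $a=w_1$ and $b=w_2-u$. Each half $\pm\sigma>0$ of $S$ is transverse, and along it we extend $(a\mp\sqrt t,\,b)$ as fibre coordinates. Put $c=a^2-b^2-t$. For small $\epsilon$ we obtain a chart
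\[
|u|,|c|,|b|\le5\epsilon,\quad|a|\le\rho,\qquad\text{in which}\qquad -t=c+b^2-a^2 .
\]
It meets the surface of Step 1 only in $\{b=c=0\}$. We also require $m<-\epsilon$.

The part $-5\epsilon\le c\le-\epsilon$ of this chart is an indefinite tube $T'$. The coordinates $(u,c,b,a)$ play the roles of $(t,x,y,z)$, the function on the core is $c$, and the second radius is $\rho$. Shrink the radii of $T$ so that it misses $T'$.

Choose $L$ with $t_1<L<\rho^2$. Let $0\le\lambda(c)\le L$ be supported in $(-5\epsilon,-\epsilon)$, equal to $L$ on $[-3\epsilon,-2\epsilon]$, and non-increasing for $c\ge-3\epsilon$. Let $0\le\chi(p,u)\le1$ be supported in $\operatorname{int}B\times(-5\epsilon,5\epsilon)$ and equal to $1$ on $B'\times[-\epsilon,\epsilon]$. Apply Lemma~\ref{modify} to $T'$ with $\mu=-\chi\lambda$. This replaces $t$ by
\[
\tilde t=a^2-b^2-c+\chi(p,u)\lambda(c)\beta(b,a).
\]
The new function on the core has $c$--derivative at least $1$ for $c\ge-3\epsilon$. So we may shrink $T'$ into $\{c\le-3\epsilon\}$.

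\smallskip
\emph{Step 3: prolonging the core.}
Let $p\in B'$, $|u|\le\epsilon$ and $b=0$. Then $\del_c\tilde t<0$ for $c\ge-2\epsilon$. At $c=0$ we have $\tilde t=a^2$. At $c=-2\epsilon$ we have $\tilde t\ge L+2\epsilon>t_1$, since $\tilde t$ increases with $|a|$ by \eqref{signs}. Therefore, for $t\in I$ and $a^2\le t$, the equation $\tilde t=t$ has a unique solution $c=C(t,a)\in(-2\epsilon,0]$. The function $C$ is smooth and vanishes when $a^2=t$.

Let $\theta\colon[-\epsilon,0]\to[-1,1]$ equal $-1$ near $-\epsilon$ and $1$ near $0$. For $t\in I$ and $-\epsilon\le u\le0$, let $R(t,u)$ be the point of the chart with this value of $u$ and
\[
a=\theta(u)\sqrt t,\qquad b=0,\qquad c=C(t,a).
\]
For $m\le u\le-\epsilon$ put $R(t,u)=S(-\sqrt t,u)$. Then $R$ is a smooth embedded rectangle on which the new map equals $\varphi_p(t,u)$. It misses $T'$. It continues the core of $T$ smoothly across the bottom edge, and meets that core nowhere else.

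Extend $y,z$ as fibre coordinates along $R$. Extend $h$ to an interval $[x_{-1},x_1]$, with $h_x>0$ on $[x_{-1},x_0]$ and $h(p,t,x_{-1})=m(p,t)$. Define $x$ near $R$ by $h(p,t,x)=u-y^2-z^2$. After shrinking the radii, we have prolonged $T$, over $B'$, to a definite tube in which each $h(p,t,\cdot)$ has a strict minimum at its left end.

Apply Lemma~\ref{onevar} with $\eta=1$, $m_-=-\infty$ and a small $m_+$. A solution at $(p,t)$ is given by an increasing function which stays very close to $m(p,t)$ until $x$ is very close to $x_1$. Near $\del(B'\times I)$ we use $h$ itself. The resulting $\tilde h$ has values in the range of $h(p,t,\cdot)$, so Lemma~\ref{modify} replaces $h$ by $\tilde h$. Since $\tilde h_x>0$, we can now discard $T$.
\end{proof}

\runin{Deformation 3 (Absorbing):}
Here we push a finger of a zigzag through an indefinite tube. The two folds of the zigzag then take the place of the singularities of the tube.

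\begin{lemma}\label{absorb}
Let $T$ be a shallow indefinite tube over $B$, and consider a zigzag over $B$ which misses all the tubes. Suppose both embeddings are independent of $p$. Let $U\subset X$ be a connected open set containing $T$ and the base point of the zigzag, which for $p\in B$ meets neither $Z$ nor another tube. Let $N$ be any neighborhood of the spine. Then an admissible homotopy supported in $B\times(U\cup N)$ removes $T$.
\end{lemma}

\begin{proof}
Choose an arc in $U$ from the base point to the middle of the bottom edge of the core of $T$. Near each end it should follow the $x$--axis, and apart from its end points it should miss $T$ and the spine. Shrink the zigzag into $N$, so that it meets the arc only at the base point, and rescale $t$ so that $I=[-3,3]$ and $t_*=0$. Make the arc transverse by Lemma~\ref{arcs}. Choose patches $B'\subset\operatorname{int}B''$ and $B''\subset\operatorname{int}B$ such that the function $\nu$ of $T$ is supported over $\operatorname{int}B'$.

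\smallskip
\emph{Step 1: narrow zigzags.}
In Steps 1 and 2, $h$ and $u$ refer to the zigzag. Choose bounds $m_\pm$ as in Lemma~\ref{modify}, with $h(p,t,x_0)-h(p,t,x)>m_-$, and the corresponding $\beta$. Lemma~\ref{onevar} with $\eta=1$ gives a function $h^\flat$ with $h^\flat_x>0$. Indeed, there is again a solution which stays very close to $h(p,t,x_0)$ until $x$ is very close to $x_1$. Put $u^\flat=u+\beta(h^\flat-h)$. Let $f^\flat$ be $\varphi_p(t,u^\flat)$ on the part $|t|<2$ of the zigzag, and $f$ outside the zigzag. This is an auxiliary map, which we leave undefined on the rest of the zigzag.

Let $S$ be the disc made of the part $|t|\le1$ of the core of the zigzag, a ribbon along our arc, and a narrow two-sided neighborhood of the bottom edge in the slightly enlarged core of $T$. It is transverse for $f^\flat$ and misses the support of $\nu$. After changing the sign of $y$ in $T$ if necessary, the functions $y,z$ of the two charts extend to fibre coordinates along $S$. A neighborhood of $S$ is now a product of $S$ with a small $(y,z)$--square, and $f^\flat$ factors through the projection to $S$.

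Let $\gamma\subset S$ be a properly embedded arc, equipped with coordinates $(t',v)$ on $S$ near $\gamma$ in which $\gamma=\{v=0\}$. Put $x'=v-y^2+z^2$. Then $(t',x',y,z)$ is an indefinite suspension chart for $f^\flat$, whose function on the core is $x'$. Fix a compactly supported function $\lambda$, with $|\lambda|\le1/2$, such that $1+\lambda'$ has exactly two zeros, both simple. Let $\beta_0$ be given by Lemma~\ref{modify} for radii $1$ and bounds $\pm1/2$. We denote by $f^\flat[\gamma]$ the map obtained on replacing $v$ by
\[
v+\beta_\epsilon(y,z)\,\epsilon^2\lambda(x'/\epsilon^2),\qquad\text{where}\quad\beta_\epsilon(y,z)=\beta_0(y/\epsilon,z/\epsilon).
\]
Near $\gamma$, its singular set consists of two fold arcs. This construction is smooth in $\gamma$, and a single small $\epsilon$ works for a compact family of arcs.

Let $\gamma_0$ be a line $\{x=\text{const}\}$ in the core of the zigzag, with $t'=t$ and with $v-u^\flat$ a function of $(p,t)$. Push the middle of $\gamma_0$ along the ribbon and across the whole bottom edge of $T$. This gives an isotopy $\gamma_s$, fixed near the ends, such that $\gamma_1$ meets $T$ in a single line $\{x=\text{const}\}$ just above the bottom edge. Choose the coordinates along $\gamma_s$ so that, near this line, $t'$ is a function of the coordinate $t$ of $T$, and $v$ differs from the function $u$ of $T$ by a function of $(p,t)$. All these choices precede that of $\epsilon$.

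\smallskip
\emph{Step 2: moving the zigzag.}
In the chart of the zigzag, $f^\flat[\gamma_0]$ is given by a function $u^\flat+\beta_\epsilon\Lambda(p,t,x)$ with $|\Lambda|\le\epsilon^2$. This formula makes sense for all $|t|\le3$.

Both $h$ and $h^\flat+\Lambda$ have two non-degenerate critical points in $x$. Join the one pair to the other by a path of pairs $a_\tau<b_\tau$, constant for $\tau$ near $0$ and $1$. Apply Lemma~\ref{onevar} with $\eta=(x-a_\tau)(x-b_\tau)$ and the bounds $m_\pm$. Solutions exist for the same reason as before. We get a path $h_\tau$ from $h$ to $h^\flat+\Lambda$.

Follow $u+\beta(h_\tau-h)$ from $u$ to $u^\flat+\beta\Lambda$, and then go linearly to $u^\flat+\beta_\epsilon\Lambda$. For small $\epsilon$ we have $\beta=1$ near the support of $\beta_\epsilon$, so the last function satisfies \eqref{signs}. As \eqref{signs} is a convex condition, it holds along the whole path. Thus, for each $(p,t)$, every function on the path has exactly two critical points, both non-degenerate and indefinite.

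Multiply the parameter of this path by a cut-off function of $(p,t)$ equal to $1$ on $B''\times[-2,2]$. The result is an admissible homotopy, after which the map equals $f^\flat[\gamma_0]$ near $S$ for $p\in B''$. Continue with $f^\flat[\gamma_{s\chi(p)}]$, where $\chi$ is supported in $\operatorname{int}B''$ and equals $1$ on $B'$. Wherever the map changes, we keep $F=df$.

\smallskip
\emph{Step 3: removing $\nu$.}
From now on $h$ refers to $T$, and $p\in B'$. In $T$ the map is given by a function $\bar u=h+y^2-z^2+\beta_\epsilon\bar\Lambda(p,t,x)$ with $|\bar\Lambda|\le\epsilon^2$. Put $\bar h=h+\bar\Lambda$, and let $\eta=\bar h_x+\nu$ on the core. For each $(p,t)$ the function $\eta$ has exactly two zeros. Both are simple, and $\nu=0$ near them.

Since $T$ is shallow, we can choose $m$ with $\max h-\min h<m<r^2$, and a new $\beta$ for the bounds $\pm m$. For small $\epsilon$ we have $\max\bar h-\min\bar h<m$, and $\beta=1$ near the support of $\beta_\epsilon$. Apply Lemma~\ref{onevar} to $\bar h$ and $\eta$ with these bounds. Solutions exist because a function which rises, falls and rises again can join any two end values while staying arbitrarily close to the interval between them. For $(p,t)$ near the boundary we use $\bar h$ itself. Call the result $\tilde h$, and put
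\[
u_s=\bar u+s\beta(\tilde h-\bar h),\qquad F_s=d\varphi_p\circ\big(dt,\;du_s+(1-s)\nu\,dx\big).
\]
The functions $u_s$ satisfy \eqref{signs}, so $F_s$ is surjective off the core. On the core the coefficient of $dx$ is $(1-s)\eta+s\tilde h_x$, which is a positive multiple of $\eta$. Near its zeros $F_s$ is the differential of $\varphi_p(t,u_s)$, and this map has folds there. So the homotopy is admissible, and at $s=1$ we have $F=df$ throughout $T$.
\end{proof}

\section{Local sections}\label{s4}

To apply Lemma~\ref{trade} we need a sheet within reach of every point. We say that a sheet over $B$ and $V$ \emph{serves} $(p,x)\in P\times X$ if $p\in\operatorname{int}B$ and $x$ lies in the component of $f_p^{-1}(V)$ which contains the base point. The set of points served is open, and parallel sheets serve the same points.

\begin{lemma}\label{stable}
Suppose every point of a compact set $A$ is served by a member of a finite collection of sheets.
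\begin{enumerate}
\item[a)] This remains true after a sufficiently $C^0$--small change of $f$ away from the sheets.
\item[b)] If $K$ is thin and misses $A$ and the sheets, it remains true after any change of $f$ supported in a sufficiently small neighborhood of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(p,x)\in A$ choose a path in $f_p^{-1}(V)$ from $x$ to the base point of a sheet serving it. In case b), push it off $K_p$. With short segments added at its ends, this path works for all points near $(p,x)$, and it survives the changes described. Finitely many such neighborhoods cover $A$.
\end{proof}

\begin{proposition}\label{sheets}
Let $(f,F)$ be a formal map which is surjective on $\pi_1$ and is a genuine family of wrinkled fibrations near $\del P$. Let $K$ be the union of $Z$ and finitely many spines. After an admissible homotopy fixed near $K$, there are finitely many disjoint sheets, missing $K$, which together serve every point of $P\times X$.
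\end{proposition}

\begin{proof}
\emph{Step 1: near the boundary.}
Choose a smooth function $\omega$ on $P\times X$ which, for $p$ near $\del P$, is not constant on any open piece of the regular part of a fibre. A generic function will do, since vanishing to high order along the fibre is a condition of arbitrarily high codimension on jets.

Let $(p,x)\in\del P\times X$. The three local models show that $x$ is joined within its fibre to a regular point $x'$. No open piece of a fibre lies in a spine. So we may assume that $x'\notin K_p$ and that $d\omega$ is non-zero along the fibre at $x'$. Then, for all $c$ in an interval, there are parallel sheets in $\{\omega=c\}$ which miss $K$ and serve one and the same neighborhood of $(p,x)$.

Take a finite subcover of $\del P\times X$ and choose distinct values of $c$. This gives disjoint sheets which serve all of $C\times X$, for some closed collar $C$ of $\del P$.

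\smallskip
\emph{Step 2: complete collections.}
A non-empty collection of sheets $D^i\colon\overline V_i\to X$ is \emph{complete at $p$} if $p$ is interior to all their patches and every point of every $D^i_p(\overline V_i)$ is served by a member of the collection. Step 1 gives a complete collection at each $p\in C$. We now provide one at the other parameters.

Let $p_0$ lie in the closure of $P\setminus C$. Choose a connected graph $\Gamma\subset X$ which carries $\pi_1(X)$ and which misses $K$ and the sheets of Step 1 at $p_0$. It then misses them over a patch $B\subset\operatorname{int}P$ around $p_0$. Choose a smaller patch $B'\subset\operatorname{int}B$ around $p_0$. The interiors of finitely many of the $B'$ cover the closure of $P\setminus C$. Perturb the corresponding graphs to be disjoint, and take disjoint regular neighborhoods $N$ of them. By Lemma~\ref{stable}, we can take these so small that no change in the sets $B\times N$ affects $K$, the sheets of Step 1, or their completeness over $C$.

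It suffices to deform the restriction of $(f_{p_0},F_{p_0})$ to $N$, keeping $F$ surjective, until it has a complete collection with all the paths inside $N$. Indeed, we can first make the formal map on $N$ independent of $p\in B$ by contracting $B$ to $p_0$, then apply this deformation, and cut off the whole homotopy near the boundary of $B\times N$.

Cover $\Sigma$ by convex discs $V_1,\dots,V_n$. On $n$ disjoint balls in $N$, deform the formal map to the projections $\overline V_i\times[-1,1]^2\to\overline V_i$. This creates sheets $D^i$. For each pair $i\ne j$ with $V_i\cap V_j\ne\emptyset$, choose $q\in V_i\cap V_j$ and an arc in $N$ from $D^i(q)$ to $D^j(q)$. The arcs should be disjoint, lie in a fibre near their ends, and have interiors missing the sheets. Since $\pi_1(N)\to\pi_1(\Sigma)$ is onto, we can choose them with null-homotopic images. Deform $f$, away from the sheets, to be constant on each arc, and carry $F$ along. Each $\overline V_i\cap V_j$ is connected, so $D^j$ now serves $D^i(\overline V_i\cap V_j)$. The collection is therefore complete.

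\smallskip
\emph{Step 3: serving the remaining points.}
The set $W$ of points not yet served is compact and lies over the interior of $P$. Fix $(p_0,x_0)\in W$ and a complete collection at $p_0$. By compactness there is $\epsilon>0$ such that each point $D^i_{p_0}(q)$ is served by a member whose disc contains the $\epsilon$--disc around $q$.

Choose a path $\gamma\colon[0,1]\to X$ from a point of a member $D^{i_0}$ to $x_0$. Choose $0=\sigma_0<\dots<\sigma_l=1$ so that each $f_{p_0}\gamma[\sigma_{r-1},\sigma_r]$ has diameter less than $\epsilon$, and put $q_r=f_{p_0}\gamma(\sigma_r)$. We extend $\gamma$ to $[-1,1]$ inductively. The point $D^{i_{r-1}}(q_{r-1})$ is served by a member $D^{i_r}$ with $f_{p_0}\gamma[\sigma_{r-1},\sigma_r]\subset V_{i_r}$. As $\sigma$ decreases from $-\sigma_{r-1}$ to $-\sigma_r$, let $\gamma(\sigma)$ run from this point to $D^{i_r}(q_r)$ inside $f_{p_0}^{-1}(V_{i_r})$. Then, at $p=p_0$,
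\begin{equation}\label{pair}
f_p\gamma(\pm\sigma)\in V_{i_r}\quad\text{and}\quad D^{i_r}\text{ serves }\gamma(-\sigma),\qquad\text{for }\sigma_{r-1}\le\sigma\le\sigma_r .
\end{equation}

Let $O$ be a connected open neighborhood of $x_0$ with $f_{p_0}(\overline O)\subset V_{i_l}$. All these conditions are open. So we can perturb $\gamma$ to an embedded arc, with $\gamma(1)\in O$, which misses $K$ and all the sheets, and everything persists over a patch $B\subset\operatorname{int}P$ around $p_0$. Choose $\tau\colon P\to[0,1]$ supported in $\operatorname{int}B$ and equal to $1$ near $p_0$. Finitely many of the sets $\{\tau=1\}\times O$ cover $W$. Perturb the corresponding arcs to be disjoint. Give them small disjoint tubular neighborhoods, with coordinates $(\sigma,n)\in\R\times\R^3$, $|\sigma|,|n|\le2$, in which $\gamma(\sigma)=(\sigma,0)$.

In each of these neighborhoods consider the ball $\{\sigma^2+|n|^2\le\tau(p)^2\}$. Let $\kappa_p\colon X\to X$ collapse it onto its axis. Precisely, in each disc $\{\sigma=\text{const}\}$, the map $\kappa_p$ sends the part inside the ball to the centre and stretches the rest linearly along radii. It is the identity outside the tubular neighborhoods. Define $\tilde f_p=f_p\kappa_p$ outside the balls. A ball is a union of segments $[-\sigma,\sigma]\times\{n\}$, and on such a segment we let $\tilde f_p$ run along the shortest geodesic from $f_p\gamma(-\sigma)$ to $f_p\gamma(\sigma)$. This defines a continuous family by \eqref{pair}. Replacing $\tau$ by $s\tau$ gives a homotopy from $f$ to $\tilde f$, fixed near $K$, the sheets and $\del P\times X$.

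On the complement of the open balls, $\kappa_p$ is a closed surjection with connected point preimages. So preimages there of connected sets are connected. We check that every point $x$ is served for $\tilde f$.
\begin{itemize}
\item Suppose $x$ is outside the open balls and some sheet served $\kappa_p(x)$ for $f$. Then the same sheet serves $x$ for $\tilde f$.
\item Suppose $x$ is in a ball. Its segment is mapped into some $V_{i_r}$. The left end of the segment is served by $D^{i_r}$, by \eqref{pair} and the first case. Hence so is $x$.
\item Otherwise $(p,\kappa_p(x))\in W$, so for one of our arcs $\tau(p)=1$ and $\kappa_p(x)\in O$. Within $\tilde f_p^{-1}(V_{i_l})$, the point $x$ is connected to $\gamma(1)$, and then along the axis to $\gamma(-1)$. So it is served by $D^{i_l}$.
\end{itemize}
Finally, smooth the homotopy, using Lemma~\ref{stable} a), and cover it by a homotopy of $F$.
\end{proof}

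\section{The $h$--principle}\label{s5}

\begin{theorem}\label{technical}
Let $(f,F)$ be a formal map of finite index which is a genuine family of wrinkled fibrations near $\del P$. Suppose it has finitely many zigzags, with disjoint spines, such that the interiors of their patches cover $P$. Then it is admissibly homotopic, rel a neighborhood of the spines, to a formal map with $F=df$ everywhere.
\end{theorem}

\begin{proof}
Lifting to a finite covering of $\Sigma$, we may assume that $f$ is surjective on $\pi_1$. Apply Proposition~\ref{sheets}. Cover $P\times X$ by the interiors of finitely many compact sets, each of which is served by a single sheet and lies over the patch of a single zigzag. Apply Theorem~\ref{EM} rel $Z$, the spines, the sheets and $\del P\times X$. Then chop all the tubes finely, by Lemma~\ref{chop}.

By Lemma~\ref{stable} a), the core of each tube is now served by a single sheet, and its patch lies in the patch of a zigzag. Passing to parallel copies, we give each definite tube a sheet of its own, and we forget the other sheets.

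\smallskip
\emph{The definite tubes.}
We remove these one at a time. Let $T$ be one of them, with patch $B$, and let $D$ be its sheet, with disc $V$. Make $T$ and a product neighborhood of $D$ independent of $p\in B$.

For each $p\in B$ there is an arc in $f_p^{-1}(V)$ from the core of $T$ to the base point of $D$. By general position it can be chosen to miss $Z$, the spines, the other cores and the other sheets. The same arc works for nearby parameters. So we obtain finitely many arcs $\alpha_l$, valid over compact sets $C_l$ whose relative interiors cover $B$. The set
\[
K=\bigcup_l\ C_l\times\big(\operatorname{core}(T)\cup\alpha_l\cup D\big)
\]
is thin. Choose a small closed neighborhood $\mathcal N$ of $K$ which misses $Z$, the spines and the other cores and sheets. By Lemma~\ref{stable} b), we may assume that the other definite cores stay served by their sheets after any change in $\mathcal N$. Shrink the radii of the other tubes so that they miss $\mathcal N$.

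Choose connected open sets $U_l\supset\operatorname{core}(T)\cup\alpha_l$ and a neighborhood $N$ of $D$ such that $C_l\times(U_l\cup N)\subset\mathcal N$ and $f_p(\overline U_l)\subset V$ for $p\in C_l$. Shrink $T$ into $\bigcap U_l$. Now chop $T$, so finely that the inclusions $f_p(\overline U_l)\subset V$ persist and the patch of each new tube $T_j$ lies in some $C_{l(j)}$. The $T_j$ are disjoint balls in $X$, independent of $p$.

Choose distinct parallel copies $D_j\subset N$ of $D$, with base points in $\bigcap U_l$. Join $T_j$ to the base point of $D_j$ by an arc in $U_{l(j)}$. We can choose these arcs so that the sets $T_j\cup(\text{arc})\cup D_j$ are pairwise disjoint in $X$. Apply Lemma~\ref{trade} in disjoint neighborhoods of these sets. This replaces $T$ by indefinite tubes, whose patches lie in $B$, and we pass to the next definite tube.

\smallskip
\emph{The indefinite tubes.}
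Now all the tubes are indefinite, and a neighborhood of the spines has not been touched. Give each tube a spine of its own, parallel to and different from one of the given spines, and defined over the whole patch of the tube.

We repeat the preceding argument with this spine in place of $D$, and with Lemma~\ref{absorb} in place of Lemma~\ref{trade}. There is no longer a disc $V$, so the arcs $\alpha_l$ exist simply because the complement of a thin slice is connected. The neighborhood $\mathcal N$ is chosen to miss the other cores and the other spines, and the sets $U_l$ to miss $Z$. The chopped tubes $T_j$ are shallow, and each is joined to its own parallel spine. In this way the tubes are removed one at a time, and no new ones appear. At the end $F=df$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The cusp points form a finite covering of $P$, so we can choose one of them continuously. Cover $P$ by the interiors of finitely many patches over which this cusp has a smooth family of charts. Over the first patch choose a zigzag close to the cusp. Over each subsequent patch choose a zigzag so close to the cusp that it misses the previous ones. Now apply Theorem~\ref{technical}. The last statement of the theorem is the case $k=1$.
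\end{proof}

When there is no cusp, we create zigzags by a formal isotopy.

\begin{lemma}\label{insert}
The fold model $f\colon\R^4\to\R^2$ is formally isotopic to a formal fibration containing a zigzag, by a formal isotopy supported in an arbitrarily small neighborhood of the origin, and with arbitrarily small values there.
\end{lemma}

\begin{proof}
The model is invariant under rescaling, so compact support is enough. Let $g$ be the map to $\R^2$ of some zigzag, and let $w_1,w_2$ be the singular points on its spine. Choose distinct points $v_1,v_2$ on the singular line of $f$. There are germs of diffeomorphisms with $E_i(w_i)=v_i$ and $g=\theta^i\circ f\circ E_i$ near $w_i$. Using the symmetries $t\mapsto-t$ and $z\mapsto-z$ of the model, we may take them all to preserve orientation.

Since $g(w_1)\ne g(w_2)$, there is a compactly supported isotopy $\theta_s$ of $\R^2$ whose end extends both germs $\theta^i$. Let $\chi\colon\R^4\to[0,1]$ have compact support and equal $1$ near the singular points whose values lie in the support of this isotopy. Then $(\theta_{s\chi}\circ f,\ d\theta_{s\chi}\circ df)$ is a formal isotopy, where $d\theta$ is the derivative in $\R^2$ only. Call its end $(f',F')$.

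Extend the germs $E_i$ to an embedding of a neighborhood of the segment $w_1w_2$, under which the singular line pulls back to the singular set of $g$. Shorten the $t$--interval of the zigzag, and compress the zigzag into this neighborhood, preserving $t$ and fixing a neighborhood of its two fold arcs. We have now embedded the zigzag in $\R^4$ so that $(g,dg)$ and $(f',F')$ have the same singular set on it and agree near that set.

The pair formed by the zigzag and its fold arcs has the homotopy type of an interval and its end points. The space of surjections $\R^4\to\R^2$ is homotopy equivalent to $S^2\times S^3$, hence simply connected. So $(f',F')$ is homotopic to $(g,dg)$ on the zigzag, rel a neighborhood of the fold arcs. Extend this homotopy with compact support.
\end{proof}

\section{Applications}\label{s6}

\runin{Loose fibrations and their deformations:}
We begin with the two statements about loose fibrations.

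\begin{proof}[Proof of Theorem~\ref{loose} a) and Theorem~\ref{moves} a)]
Given a formal wrinkled fibration of finite index with a fold point, create a zigzag by Lemma~\ref{insert} and apply Theorem~\ref{technical} with $k=0$. The result is genuine and loose. This proves existence in Theorem~\ref{loose} a). Uniqueness is the case of Theorem~\ref{moves} a) in which there are no moves.

So consider a formal deformation over $P=[0,1]$ between loose fibrations. We may assume that it is constant near $[0,2\epsilon]$ and near $[1-2\epsilon,1]$, so that it has zigzags over these two patches.

Suppose first that there is a smooth path of fold points over $[0,1]$. Each spine contains only two singular points, so by sliding the path along the fold we can make it miss the spines. Choose fold charts along the path. Apply Lemma~\ref{insert} in these charts, cutting off the isotopy parameter near $\del P$, to create a third zigzag over $[\epsilon,1-\epsilon]$. Theorem~\ref{technical} now gives a genuine deformation. It has the same moves, because an admissible homotopy is constant near every singular point that is not a fold.

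In general, subdivide $[0,1]$, at moments when no move occurs, into intervals which admit such paths of fold points. At each interior subdivision point, insert a formal isotopy to a loose genuine fibration, followed by its reverse. Then apply the previous case to each piece.
\end{proof}

\runin{A rigid broken fibration:}
To prove Theorem~\ref{loose} b) we need an isotopy invariant which is not formal. Let $f_s$, $s\in[0,1]$, be an isotopy of fibrations which have only folds. For $w=(s,q)\in[0,1]\times\Sigma$, the fibre $f_s^{-1}(q)$ is a surface with finitely many cone points. Separating the two halves of each cone gives a closed surface. Let $H(w)$ be its first homology with $\Z/2$ coefficients, equipped with the intersection form.

Near a point $w_0$, the fold charts at the cone points give functions $v_1,\dots,v_n$ on $[0,1]\times\Sigma$. The $j$th cone becomes an annulus where $v_j>0$, and two discs where $v_j<0$. So the closed surface at $w$ is obtained from the one at $w_0$ by attaching a handle for each $j$ with $v_j(w)>0$. Let $a_j(w)$ be the class of the core circle of the $j$th annulus, and let $M(w)\subset H(w)$ be the span of these classes. Surgery along the circles gives a canonical isomorphism
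\[
M(w)^\perp/M(w)\cong H(w_0),
\]
which preserves the intersection forms. Surgering in two stages gives the same isomorphism.

\begin{definition}
An isotropic system on $Y\subset[0,1]\times\Sigma$ is a choice of isotropic subspaces $L(w)\subset H(w)$, $w\in Y$, such that for every $w_0\in Y$ and all $w\in Y$ near $w_0$, the space $L(w)$ is the preimage of $L(w_0)$ in $M(w)^\perp$. We say that $f_s$ admits an isotropic system if $\{s\}\times\Sigma$ does.
\end{definition}

Each of $L(w)$ and $L(w_0)$ determines the other. Hence two systems on a connected set which agree at one point are equal. Moreover, for a continuous family of circles in the regular parts of the fibres, membership in $L$ is a locally constant condition.

\begin{proposition}\label{rigid}
For fibrations with only folds, admitting an isotropic system is invariant under isotopy. A loose fibration admits none.
\end{proposition}

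\begin{proof}
Fix $w_0=(s_0,q_0)$ and a small product neighborhood $I\times V$ of it, such that each $v_j$ vanishes somewhere on each slice $\{s\}\times V$. Taking preimages, every isotropic subspace of $H(w_0)$ defines a system on $I\times V$.

We claim that every system $L$ on a slice $\{s\}\times V$ is the restriction of one of these. By definition, $a_j\in L$ at the points of $\{v_j>0\}$ which are close to a point of $\{v_j=0\}$. Every component of $\{v_j>0\}$ in the slice contains such points. So $a_j\in L$ wherever $v_j>0$, and therefore $M\subset L\subset M^\perp$ on the slice. The subspace $L(w)/M(w)\subset H(w_0)$, at any one point $w$ of the slice, defines a system which agrees with $L$ at $w$, and hence on the whole slice. This proves the claim.

Cover $\Sigma$ by finitely many such discs $V$, with a common interval $I$ around $s_0$. A system on $\{s\}\times\Sigma$, with $s\in I$, extends over each $I\times V$. The extensions agree on overlaps, since each $I\times\{q\}$ is connected. So the existence of a system is locally constant in $s$, which proves the first statement.

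Now suppose that a fibration has both a zigzag and an isotropic system $L$. Fix $t=t_*$, and let $u_1<u_2$ be the two critical values of $h$. For $u_1<v<u_2$, the curve $\{y=0,\ h-z^2=v\}$ has a circle component $B_v$ around the local maximum of $h$. The inequalities of Definition~\ref{zigzag} ensure that this circle lies in the chart. For $v$ close to $u_2$ it is the core circle of the annulus at that fold, so $[B_v]\in L$. By local constancy, $[B_v]\in L$ for all $v\in(u_1,u_2)$.

For $v$ close to $u_1$, the core circle at the other fold is the component $A_v$ of $\{z=0,\ h+y^2=v\}$ around the local minimum of $h$. So $[A_v]\in L$ as well. But $A_v$ and $B_v$ meet transversely in exactly one point, which lies on the $x$--axis between the two critical points. This contradicts isotropy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{loose} b)]
Auroux, Donaldson and Katzarkov \cite[Section 8.2]{ADK} constructed a broken fibration $f_0\colon S^4\to S^2$ with no Lefschetz singularity and with one fold circle, mapped diffeomorphically onto the equator. Its fibres are tori over one open hemisphere and spheres over the other. Let $L$ be spanned by the class of the vanishing cycle over the first hemisphere, and let $L=0$ elsewhere. This is an isotropic system. By part a), $f_0$ is formally isotopic to a loose fibration $f_1$, which again has one fold circle and no other singularity. By Proposition~\ref{rigid}, $f_0$ and $f_1$ are not isotopic.
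\end{proof}

\runin{The number of moves:}
A single birth makes any fibration loose, and this gives the general bound.

\begin{proof}[Proof of Theorem~\ref{moves} b)]
Let $(f_s,F_s)$ be a formal deformation between wrinkled fibrations, constant near the ends. By general position there is a path $x(s)$ of points at which $F_s$ is surjective. Near $x(s)$, replace $f_s$ by a map whose differential at $x(s)$ is $F_s$. After an admissible homotopy we then have $F=df$ near this path, and there is a smooth family of charts along it in which $f_s$ is a linear projection.

Perform one and the same birth in all these charts. We obtain a formal deformation, with the same moves as before, which has cusps at every moment. Its ends are genuine and loose, and they differ from $f_0$ and $f_1$ by one birth each. Part a) now gives the first statement and the upper bound. The lower bound is immediate.

For the two fibrations of Theorem~\ref{loose} b) we have $d_{\rm for}=0$ and $d\ne0$. Neither has a cusp, and every move changes the number of cusps, so $d\ne1$. Hence $d=2$.
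\end{proof}

For broken fibrations, Lekili's birth move is the birth above followed by the replacement of each of the two cusps by a Lefschetz singularity \cite[Section 3]{L}.

\begin{corollary}
Two formally isotopic broken fibrations become isotopic, through broken fibrations, after one such birth on each.
\end{corollary}

\begin{proof}
Perform the move along a formal isotopy, as in the last proof. The replacement of the cusps is supported arbitrarily close to them, so a zigzag survives. The two resulting broken fibrations are loose and formally isotopic, and Theorem~\ref{loose} a) applies.
\end{proof}

\runin{Counting isotopy classes:}
Our theorems reduce questions about isotopy to obstruction theory. Here is an example.

\begin{corollary}
Let $X$ be simply connected, and let $f_0$ be a loose wrinkled fibration with singular set $Z$. Consider the loose wrinkled fibrations $f$ with singular set $Z$ such that, rel a neighborhood of $Z$, the map $f$ is homotopic to $f_0$ and the oriented bundle $\ker df$ on $X\setminus Z$ is isomorphic to $\ker df_0$. These fall into at most four isotopy classes.
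\end{corollary}

\begin{proof}
Transport $df$ along the homotopy to a bundle map covering $f_0$. We must compare it with $df_0$, rel a neighborhood of $Z$, as a section of a bundle whose fibre is homotopy equivalent to $S^2\times S^3$. The successive differences lie in
\[
H^2(X,Z;\Z),\qquad H^3(X,Z;\Z^2),\qquad H^4(X,Z;(\Z/2)^2).
\]
On a generator of $\pi_2$ of the fibre, the kernel bundle is $TS^2$. So twice the first difference is the relative difference of the Euler classes of $\ker df$ and $\ker df_0$, which is zero. The first group is torsion free, being an extension of $H^2(X)$ by $H^1(Z)$. The second group vanishes because $H_1(X\setminus Z)=0$, and the third has four elements. Now apply Theorem~\ref{loose} a).
\end{proof}

\section{A summary and further questions}

For maps of finite index, the table compares genuine and formal fibrations.

\begin{center}
\begin{tabular}{l|l}
Singularities & Genuine $\longrightarrow$ formal\\ \hline
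at least one cusp & bijective on components and on all homotopy groups\\
folds, no cusp & onto on components, bijective on the loose ones, not always injective\\
no fold & not always onto on components
\end{tabular}
\end{center}

Several questions remain. Our isotopies need not keep the fibres connected, unlike the deformations of \cite{GK}, and for applications to Floer-theoretic invariants one would like them to. We have not computed $d_{\rm for}$ in general. Finally, we do not know whether every fibration with only folds, and with at least one, is either isotopic to a loose fibration or admits an isotropic system.

\appendix
\section{Transverse arcs}

The following is a case of Gromov's theorem on directed embeddings \cite[2.4.5]{G}. We include a proof of the form used in Section~\ref{s3}.

\begin{lemma}\label{arcs}
Let $\gamma\subset X$ be a compact embedded arc, and let $f_p$ be a family of submersions near $\gamma$, with $p$ in a closed ball $B$. Suppose $\gamma$ is transverse near its ends for every $f_p$. Then there is a smooth family of embedded arcs $\gamma_p$, arbitrarily $C^0$--close to $\gamma$ and equal to it near the ends, such that $\gamma_p$ is transverse for $f_p$.
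\end{lemma}

We use one-dimensional convex integration \cite[Chapter 17]{EM3} in the following form, which holds with compact parameters. Let $\mathcal R$ be an open set of $1$--jets of paths $[0,1]\to\R^3$. Suppose $\mathcal R$ has a continuous section over the zero path, whose derivative component vanishes near the ends. Suppose also that, in each fibre over the zero path, the path component of $\mathcal R$ containing this section has convex hull $\R^3$. Then $\mathcal R$ has arbitrarily $C^0$--small solutions which vanish near the ends.

\begin{proof}
Put $\xi_p=\ker df_p$. Choose a family of metrics for which $\gamma$ is orthogonal to $\xi_p$ near its ends. Let $C_p$ be the open cone of vectors making an angle less than $\pi/4$ with the plane $\xi_p^\perp$.

We first show that a family of embedded arcs $\gamma_p$, nowhere tangent to $\xi_p$ and equal to $\gamma$ near the ends, can be $C^0$--perturbed rel its ends to have tangents in $C_p$. Describe nearby arcs as sections of the normal bundle $\nu$ of $\gamma_p$, so that they are automatically embedded. Over the zero section, the fibre of the resulting open relation is $C_p\cap(\gamma_p'+\nu)$. Since $\gamma_p'\notin\xi_p$, the set $\ell=\xi_p^\perp\cap(\gamma_p'+\nu)$ is an affine line, and it lies in this fibre. The point of $\ell$ nearest to $\gamma_p'$ gives the required section. Any point of $\gamma_p'+\nu$, when translated far enough in either direction parallel to $\ell$, is joined to $\ell$ by a segment in $C_p$. So the convex hull condition holds, and convex integration applies.

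The same argument applies with $\xi_{\lambda p}$ and $C_{\lambda p}$ in place of $\xi_p$ and $C_p$, where $\lambda\in[0,1]$ is fixed and $B$ is identified with the unit ball. On a compact neighborhood of $\gamma$, choose an integer $n$ such that $C_p$ misses $\xi_q$ whenever $|p-q|\le1/n$. A generic perturbation of $\gamma$ rel its ends is nowhere tangent to $\xi_0$, and we start with this constant family. If $\gamma_p$ is nowhere tangent to $\xi_{jp/n}$, we perturb it to have tangents in $C_{jp/n}$. It is then nowhere tangent to $\xi_{(j+1)p/n}$. After $n$ steps we have the required family.
\end{proof}

\end{document}
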